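\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{problem}[equation]{Problem}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\so}{\mathcal{O}}
\newcommand{\se}{\mathcal{E}}
\newcommand{\sff}{\mathcal{F}}
\newcommand{\sm}{\mathcal{M}}
\newcommand{\sn}{\mathcal{N}}
\newcommand{\spp}{\mathcal{P}}
\newcommand{\stt}{\mathcal{T}}
\newcommand{\sv}{\mathcal{V}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mor}{Mor}
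\DeclareMathOperator{\Spa}{Spa}
\newcommand{\hSym}{\widehat{\Sym}\,}

\begin{document}
\title{The $p$-adic cohomology of Banach-Colmez spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the $p$-adic pro-\'etale cohomology of all Banach-Colmez spaces over an algebraically closed field. Such a space is the product of a perfectoid space and a space with no slope in $[0,1]$. We show that the second factor is simply connected, that it has trivial cohomology with finite coefficients, and that its $\Q_p$-cohomology is that of a completed derived symmetric algebra on the Fargues-Fontaine curve. We deduce that all morphisms of diamonds between Banach-Colmez spaces of vector bundles of slopes $>1$ are polynomial, and we classify Banach-Colmez spaces up to isomorphism of diamonds. The proofs write the second factor as a quotient of a perfectoid ball by a $\Q_p$-vector space and decomplete the functions on the ball.
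\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Fix a prime $p$ and a complete algebraically closed extension $C$ of $\Q_p$. Denote by $F$ the tilt of $C$ and by $X$ the Fargues-Fontaine curve attached to $F$ and $\Q_p$.

\subsection{The problem}
Banach-Colmez spaces \cite{Col} are the sheaves built from $\Q_p$ and the affine line $\mathbb{A}^1_C$ by extensions, kernels, and cokernels. By a theorem of Le Bras \cite{LB}, they are the sheaves $\BC(\se)$ of derived sections of the complexes
\begin{equation}\label{types}
\se=\sm\oplus\spp\oplus\stt\oplus\sn[1]
\end{equation}
on $X$, where $\stt$ is a torsion coherent sheaf and $\sm,\spp,\sn$ are vector bundles with slopes in $[0,1]$, $(1,\infty)$, and $(-\infty,0)$, respectively. They are diamonds, and in the work of Fargues-Scholze \cite{FS} they take the place of affine spaces. For $\ell\neq p$, their $\ell$-adic cohomology is well understood.

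For $p$-adic coefficients, the answer is known for two basic families, which behave very differently. The first consists of the affine spaces. These are simply connected and $\Fp$-acyclic, and Colmez-Nizio{\l} \cite{CN} and Le Bras \cite{LB} proved that
\begin{equation}\label{affine}
H^i(\mathbb{A}^d_C,\Q_p)\simeq\Omega^i(\mathbb{A}^d_C)^{\mathrm{d}=0},\quad i\geq 1.
\end{equation}
The second consists of the spaces $\BC(\sm)$, which are products of some $\Q_p^m$ and a perfectoid open ball. Their cohomology is read off from their rings of functions. A perfectoid ball has many Artin-Schreier coverings, and it does not remember its group law: the spaces $\BC(\so(1/h))$, $h\geq1$, are all isomorphic as diamonds.

Now consider $\BC(\so(2))$, whose space of $C$-points is $(\mathbf{B}^+_{\mathrm{cr}})^{\varphi=p^2}$. It is an extension of the affine line by the perfectoid disc, and it is not clear which of the two it should resemble. This leads to:

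\begin{problem}\label{problem}
Compute the $p$-adic cohomology of an arbitrary Banach-Colmez space. Decide when such a space is simply connected, and when two such spaces are isomorphic as diamonds.
\end{problem}

\subsection{The main result}
We call $\se$ and $\BC(\se)$ \emph{non-special} if $\sm=0$ in \eqref{types}. Let $\se^\vee$ be the derived dual of $\se$. We write $\hSym\se^\vee$ for the completion of the sum of the derived symmetric powers $\Sym^k\se^\vee$ in which polynomials are replaced by entire series (see Section~\ref{sec-sym}).

\begin{theorem}\label{main}
Let $W=\BC(\se)$ be a non-special Banach-Colmez space.
\begin{enumerate}
\item There is a quasi-isomorphism
$$\R\Gamma(W,\Q_p)\simeq\R\Gamma(X,\hSym\se^\vee).$$
\item We have $\R\Gamma(W,\Z/n)\simeq\Z/n$ for all $n\geq1$.
\item $W$ is simply connected.
\end{enumerate}
\end{theorem}

We prove (1), and the $p$-primary part of (2), over an arbitrary affinoid perfectoid base. Since the remaining factor $\BC(\sm)$ is perfectoid, this computes the $p$-adic cohomology of every Banach-Colmez space (Corollaries \ref{general-rational} and \ref{general-finite}). Both (2) and (3) fail whenever $\sm\neq0$.

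So $\BC(\so(2))$ resembles the affine line. None of the nontrivial finite coverings of the discs that fiber it extends to the total space.

\subsection{Rigidity}
Our computation allows any Banach-Colmez space $W'$ as coefficients. In degree $0$ it then describes the set $\Mor(W,W')$ of all morphisms of diamonds over $F$, additive or not.

\begin{corollary}\label{rigid}
\begin{enumerate}
\item Let $\spp$ and $\sv$ be vector bundles with slopes $>1$ and $\geq0$, respectively. Then all morphisms $\BC(\spp)\to\BC(\sv)$ are polynomial:
$$\Mor(\BC(\spp),\BC(\sv))=\bigoplus_{k\geq0}H^0(X,\Sym^k\spp^\vee\otimes\sv).$$
Only finitely many summands are nonzero.
\item Let $\sn$ have slopes $<0$. Then every morphism from $\BC(\sn[1])$ to a Banach-Colmez space is the sum of a constant and a group homomorphism.
\end{enumerate}
\end{corollary}

For instance, the only endomorphisms of the diamond $\BC(\so(2))$ are the maps $w\mapsto aw+b$, with $a\in\Q_p$ and $b\in H^0(X,\so(2))$. The last part of Problem \ref{problem} has the following answer.

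\begin{theorem}{\rm (Classification)}\label{classification}
Let $\se,\se'$ be as in \eqref{types}. The diamonds $\BC(\se)$ and $\BC(\se')$ are isomorphic over $F$ if and only if:
\begin{enumerate}
\item $\spp\simeq\spp'$, $\stt\simeq\stt'$, and $\sn\simeq\sn'$;
\item $\deg\sm=\deg\sm'$, and the slope $0$ occurs in both $\sm$ and $\sm'$ or in neither.
\end{enumerate}
\end{theorem}

\subsection{Cohomology on the Fargues-Fontaine curve}
We first compute the cohomology of the period sheaves $\BB_I$ and take Frobenius invariants only at the end. A non-special $\se$ is the cone of a map $u:\so^h\to\so(1)^d$. Hence
$$W=D^d/\Q_p^h,$$
where $D=\BC(\so(1))$ is the perfectoid open disc, with its multiplicative group law. Functions on $D^d$ can be expanded in monomials $q^a$, $a\in\Z[1/p]^d$, and $\Q_p^h$ acts on each monomial by a character. The slope condition forces this character to be far from trivial when $a$ has a large denominator. An argument of Tate then shows that these monomials contribute no cohomology.

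After rescaling by powers of $p$, only the entire functions of $x=\log q$ remain. On these, $\Q_p^h$ acts by translations, so its cohomology is a Koszul complex of derivations. This Koszul complex is $\hSym\se^\vee$.

\subsection{Finite coefficients}
In characteristic $p$ the same decompletion leaves only the constants. This gives a uniform acyclicity statement: all reduced $\Fp$-classes on a ball in $W$ die when the ball is shrunk by a fixed power of $p$ (Proposition \ref{uniform}). A finite Galois covering has $p$-group monodromy on a generic ball, so it splits on a generic ball of controlled size. A transfer argument moves this splitting to the origin, and rescaling gives simple connectedness.

\subsection{Related work}
The representation of pro-\'etale cohomology by a complex on the Fargues-Fontaine curve, glued from $\BB_I$-cohomology, is due to Bosco \cite{Bos}, Colmez-Gilles-Nizio{\l} \cite{CGN}, and Ansch\"utz-Le Bras-Mann \cite{ALBM}. We use the description by two intervals as in \cite[Sec.\,2.2, Sec.\,4.1]{CGN}. The comparison theorems of \cite{Bos} and \cite{CGN} concern rigid analytic varieties and are not used here. In particular, we obtain a new proof of \eqref{affine}.

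The linear part of Problem \ref{problem}, that is, the computation of homomorphisms and extensions between Banach-Colmez spaces, was solved by Le Bras \cite{LB} and Ansch\"utz-Le Bras \cite{ALB}. It corresponds to the summand $\Sym^1$ in our formulas. Graham-van Hoften-Howe \cite[Rem.\,1.1.6]{GHH} expect a Fourier theory for functions on Banach-Colmez spaces with slopes in $[0,1]$, the range complementary to ours. Howe \cite{How} attaches tangent Banach-Colmez spaces to diamonds equipped with an additional structure; by Corollary \ref{rigid}, morphisms between the spaces $\BC(\spp)$ can be differentiated without one. Fargues \cite{Far} proved that the punctured space $\BC(\so(n))\setminus\{0\}$ over $\overline{\mathbf{F}}_p$ is simply connected for $n>2$. Theorem \ref{main}(3) is instead a statement over $F$, and its threshold depends on the coefficient field (Section \ref{ex-line}).

Our tools are classical. Lemma \ref{tate} adapts Tate's method \cite{Tate}, in the form used for tori in \cite[Lemma 5.5]{Sch1} and \cite{ALBM}, to an action by arbitrary translations. Lemma \ref{vanest} is van Est's integration map. Lemma \ref{transfer} is a form of Dwork's transfer principle; for the splitting of coverings of $p$-adic discs, see Dwork-Robba \cite{DR} and L\"utkebohmert \cite{Lut}.

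\subsubsection*{Notation and conventions}
We fix $\varpi\in F$ with $|\varpi|=p^{-1}$. The letter $S=\Spa(R,R^+)$ always denotes an affinoid perfectoid space over $F$, and $R$ carries its spectral norm. Sheaves and cohomology refer to the v-topology on perfectoid spaces over $F$; the same proofs work for the pro-\'etale topology. We put $W_S=W\times S$. A locally profinite set is identified with the sheaf it represents. We write $[A\to B]$ for a mapping fiber and $C^\bullet(\Gamma,-)$ for continuous cochains. Tate twists are ignored.

\section{Banach-Colmez spaces and the Fargues-Fontaine curve}
We collect the facts about the curve that we need, and then present non-special spaces as quotients of balls.

\subsection{Period sheaves}
For $r>0$, set $|\sum[x_n]p^n|_r=\sup_n|x_n|^rp^{-n}$ on $W(R^+)[1/p[\varpi]]$. For a compact interval $I\subset(0,\infty)$ with rational endpoints, let $\BB_I(S)$ be the completion of this ring for $\|\cdot\|=\max_{r\in I}|\cdot|_r$. Put $B_I=\BB_I(\Spa F)$. Frobenius gives isomorphisms $\varphi:\BB_{pI}\to\BB_I$. We use the following standard facts (see \cite[Sec.\,II.1, Prop.\,II.2.1]{FS}, \cite[Prop.\,8.8]{Sch2}).
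\begin{enumerate}
\item[(B1)] $\BB_I$ and $\so$ are sheaves with no higher cohomology on $S$. The higher cohomology of $\so^+$ on $S$ is almost zero.
\item[(B2)] For a profinite set $P$, the ring $\BB_I(S\times P)$ is the ring of continuous maps $P\to\BB_I(S)$. Also $\BB_I(R\langle y^{1/p^\infty}\rangle)=\BB_I(S)\langle[y]^{1/p^\infty}\rangle$. Both follow from the same formulas for Witt vectors.
\item[(B3)] $B_I$ is a principal ideal domain, and its nonzero elements are non-zero-divisors in $\BB_I(S)$.
\end{enumerate}

When $I$ and $J$ occur together, we take $I=[r,pr]$ and $J=[r,r]$ for some rational $r>0$. A perfect complex $\sff$ on $X$ gives perfect complexes $\sff_I,\sff_J$ over $B_I,B_J$. The complex of sheaves $S\mapsto\R\Gamma(X_S,\sff)$ is
\begin{equation}\label{tau}
\R\tau_*\sff=[\sff_I\otimes^{\LL}_{B_I}\BB_I\xrightarrow{\varphi-1}\sff_J\otimes^{\LL}_{B_J}\BB_J].
\end{equation}

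\subsection{Banach-Colmez spaces}
Vector bundles on $X$ are sums of the stable bundles $\so(\lambda)$, and slopes add under tensor products \cite{FF}. The following facts are in \cite[Sec.\,II.2]{FS}. We have $H^0(X_S,\so(\lambda))=0$ for $\lambda<0$ and $H^1(X,\so(\lambda))=0$ for $\lambda\geq0$. For $\se$ as in \eqref{types}, the complex $\R\tau_*\se$ is concentrated in degree $0$; this sheaf is $\BC(\se)$. We have $\BC(\so)=\Q_p$, and an isomorphism of groups
$$D:=1+\so^{\circ\circ}\xrightarrow{\sim}\BC(\so(1)),\quad z\mapsto\log[z].$$
Finally, if $m$ is the multiplicity of $\so$ in $\sm$, there is an isomorphism of diamonds
\begin{equation}\label{special}
\BC(\sm)\simeq\Q_p^m\times D^{\deg\sm}.
\end{equation}

\subsection{Presentations}
\begin{lemma}\label{presentation}
A non-special $\se$ is isomorphic to the cone of a map $u:\so^h\to\so(1)^d$. For any such $u$, if $a\in\Q_p^d=\Hom(\so(1)^d,\so(1))$ and $a\circ u=0$, then $a=0$.
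\end{lemma}
\begin{proof}
By \cite[Prop.\,II.3.1]{FS}, every bundle $\sv$ with slopes $\geq0$ fits into an exact sequence $0\to\so(-1)^k\to\so^l\to\sv\to0$. Taking $\sv=\spp(-1)$ and twisting presents $\spp$. Taking $\sv=\sn^\vee$ and dualizing presents $\sn[1]$.

The sheaf $\stt$ is a sum of cyclic sheaves, each supported at one point. Consider one of them, of length $m$. Choose $t,s\in H^0(X,\so(1))$ such that the divisor of $t$ is this point and $s$ does not vanish there. If $N$ is the nilpotent Jordan block of size $m$, then $t+sN:\so^m\to\so(1)^m$ is injective with the required cokernel.

If $a\circ u=0$, then $a$ comes from $\Hom(\se,\so(1))$. This group vanishes for each of $\spp$, $\stt$, and $\sn[1]$.
\end{proof}

From now on, unless stated otherwise, $\se$ is non-special, $W=\BC(\se)$, and a presentation $u$ is fixed. Put $V=\Q_p^h$. Applying $\R\tau_*$ gives an exact sequence of sheaves
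\begin{equation}\label{quotient}
0\to V\xrightarrow{\varepsilon}D^d\to W\to0,\qquad u_i(v)=\log[\varepsilon_i(v)].
\end{equation}
For $a\in\Q_p^d$, write $\varepsilon(v)^a=\prod_i\varepsilon_i(v)^{a_i}\in1+\mathfrak{m}_F$.

\begin{lemma}\label{far}
Let $\gamma_1,\dots,\gamma_h$ be a basis of $V$, and set $\delta(a)=\max_j|\varepsilon(\gamma_j)^a-1|$. Then $\delta(a)\to1$ as $a\to\infty$ in $\Q_p^d$.
\end{lemma}
\begin{proof}
The function $\delta$ is continuous, and it is nonzero for $a\neq0$ by Lemma \ref{presentation}. So it has a positive lower bound on the unit sphere of $\Q_p^d$. Now use $\delta(p^{-k}a)=\delta(a)^{1/p^k}$.
\end{proof}

\section{Symmetric complexes on the Fargues-Fontaine curve}\label{sec-sym}
Here we define the right-hand side of Theorem \ref{main}(1) and simplify it in the main cases.

\subsection{Definition}
For a Banach $\Q_p$-algebra $B$, let $B\{x\}$ be the ring of entire series in $x=(x_1,\dots,x_d)$. These are the series $\sum b_\nu x^\nu$ with $\|b_\nu\|\rho^{|\nu|}\to0$ for all $\rho>0$. For $v\in V$, put $\partial_v=\sum_iu_i(v)\,\partial/\partial x_i$. Let
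$$K_I(S)=\BB_I(S)\{x\}\otimes_{\Q_p}{\textstyle\bigwedge^\bullet}V^*$$
be the Koszul complex of these commuting derivations, placed in degrees $[0,h]$.

We extend $\varphi$ by $\varphi(x_i)=px_i$ and by the identity on $V^*$. It commutes with $\partial_v$ because $\varphi(u_i(v))=pu_i(v)$. Give $x_i$ and $V^*$ weight $1$. The part of weight $k$ is the value on $I$ of the complex
$$\Sym^k\big(\so(-1)^d\xrightarrow{u^\vee}\so^h\big)=\Sym^k\se^\vee.$$
We denote the system of the $K_I(S)$, with $\varphi$, by $\hSym\se^\vee$. For a perfect complex $\sff$ on $X$, set
\begin{equation}\label{defsym}
\R\Gamma(X_S,\hSym\se^\vee\otimes\sff):=[K_I(S)\otimes^{\LL}_{B_I}\sff_I\xrightarrow{\varphi-1}K_J(S)\otimes^{\LL}_{B_J}\sff_J].
\end{equation}
By Theorem \ref{comparison} below, this does not depend on $u$ or $r$, up to quasi-isomorphism.

\subsection{Computations}
The kernel of $u^\vee$ is $\spp^\vee$, so we can regard $\spp_I^\vee$ as a module of linear forms in $x$.

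\begin{lemma}\label{koszul}
The following identifications are compatible with $\varphi$ and with restriction in $I$.
\begin{enumerate}
\item $H^0(K_I(S))$ is the ring of entire series over $\BB_I(S)$ in a basis of $\spp_I^\vee$.
\item If $\se=\spp$, then $K_I(S)$ has no higher cohomology.
\item If $\se=\sn[1]$, then $K_I(S)\simeq\bigoplus_i\BB_I(S)\otimes_{B_I}\bigwedge^i\sn_I^\vee[-i]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The complex $K_I(S)$ depends only on the $B_I$-linear map $u:B_I^h\to B_I^d$. By (B3), we can choose bases in which $u$ is diagonal, with nonzero entries $b_1,\dots,b_m$. Then $K_I(S)$ is the Koszul complex of the operators
$$b_1\,\partial/\partial x_1,\ \dots,\ b_m\,\partial/\partial x_m,\ 0,\ \dots,\ 0.$$
The $b_i$ are non-zero-divisors, so $H^0$ consists of the series in $x_{m+1},\dots,x_d$. This is (1).

Entire series have entire primitives. So, when $b_i$ is a unit, we may remove the variable $x_i$ and the corresponding operator. In case (2), $u$ is split injective, so $m=h$ and all the $b_i$ are units. In case (3), $u$ is surjective, so $m=d$ and all the $b_i$ are units. The quasi-isomorphism in (3) sets $x=0$ and restricts alternating forms to $\sn_I=\ker u$. This description does not involve the bases, which gives the compatibilities.
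\end{proof}

\section{Pro-\'etale cohomology}
We now compare the $\BB_I$-cohomology of $W$ with the complex $K_I$. The first step also works in characteristic $p$, and we will use it again in Section \ref{sec-etale}.

\subsection{Decompletion}\label{sec-decomp}
\subsubsection{Balls}
We treat two cases at once:
$$\begin{array}{llll}
\text{case (0):}& B=\BB_I(S),& \chi(v)=[\varepsilon(v)],& \varrho=p^2;\\
\text{case ($p$):}& B=R,& \chi(v)=\varepsilon(v),& \varrho=\varpi.
\end{array}$$
Choose a lattice $\Gamma\subset V$, with basis $\gamma_1,\dots,\gamma_h$, so small that
$$|\varepsilon_i(\gamma)-1|\leq|\varpi|,\qquad\|\chi_i(\gamma)-1\|\leq p^{-4}\qquad(\gamma\in\Gamma).$$
This choice does not depend on $S$. For $n\in\Z$, put
$$D_n=\{|z-1|\leq|\varpi|^{1/p^n}\}\subset D,\qquad\Gamma_n=p^{-n}\Gamma,\qquad W_n=D_n^d/\Gamma_n.$$
By \eqref{quotient}, $W$ is the colimit of the $W_n$. Hence
\begin{equation}\label{limit}
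\R\Gamma(W_S,-)\simeq\R\lim_n\R\Gamma(W_{n,S},-).
\end{equation}
Multiplication by $p^n$ identifies $W_n$ with $W_0$, and it turns the transition maps into $p:W_0\to W_0$.

\subsubsection{Rings of functions}
Let $\Lambda=B[q^a:a\in\Z[1/p]^d]$ be the group algebra. We let $V$ act on it by $v(q^a)=\chi(v)^aq^a$. Let $\sigma$ be the $B$-linear automorphism $q^a\mapsto q^{pa}$; it satisfies $v\circ\sigma=\sigma\circ(pv)$. With $\Sigma=(\Z[1/p]\cap[0,1))^d$, set
$$A^{\an}=B\Big\langle\frac{q_1-1}{\varrho},\dots,\frac{q_d-1}{\varrho}\Big\rangle,\qquad A=\widehat{\bigoplus_{a\in\Sigma}}\,A^{\an}q^a,$$
with the Gauss norm and the maximum norm, respectively. Then $A$ is a Banach algebra in which $\Lambda$ is dense. The map $\sigma$ extends to an endomorphism of $A$ of norm $\leq1$ that preserves $A^{\an}$.

An element $\gamma\in\Gamma$ moves $(q_i-1)/\varrho$ by $(\chi_i(\gamma)-1)q_i/\varrho$. So $\Gamma$ acts continuously by isometries on $A$, it preserves each summand, and
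\begin{equation}\label{small}
\|\gamma-1\|\leq p^{-2}\quad\text{on }A^{\an}.
\end{equation}
We also write $\sigma$ for the map on $\Gamma$-cohomology induced by $\sigma$ together with $p:\Gamma\to\Gamma$.

\begin{lemma}{\rm (Decompletion)}\label{tate}
There is an integer $k_0$, independent of $S$, with the following property. Let $\pi:A\to A$ be the projection onto the summands with $p^{k_0}a\in\Z^d$. Then there are $\Gamma$-equivariant operators $s_1,\dots,s_h$ on $A$, of norm $\leq p^{1/2}$, such that
$$1-\pi=\sum_j(\gamma_j-1)s_j.$$
Moreover, $\sigma^{k_0}\pi(A)\subset A^{\an}$.
\end{lemma}
\begin{proof}
We claim that, if $k_0$ is large and $p^{k_0}a\notin\Z^d$, then there is an index $j=j(a)$ such that $c=\chi(\gamma_j)^a$ satisfies
$$c-1\in B^\times,\qquad\|(c-1)^{-1}\|\leq p^{1/2}.$$
Choose $j$ so that $e=\varepsilon(\gamma_j)^a$ satisfies $|e-1|=\delta(a)$. In case ($p$), the claim follows at once from Lemma \ref{far}. In case (0), we have $c-1=[e-1]+py$ with $\|y\|\leq1$. The norm of $[e-1]^{-1}$ is $\delta(a)^{-\max I}$, which is $\leq p^{1/2}$ for large $k_0$ by the same lemma. A geometric series gives the claim.

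Identify $A^{\an}q^a$ with $A^{\an}$. The operator $\gamma_j-1$ becomes
$$c\gamma_j-1=(c-1)\big(1+(c-1)^{-1}c\,(\gamma_j-1)\big).$$
By \eqref{small}, it has an inverse of norm $\leq p^{1/2}$, and this inverse commutes with $\Gamma$. Define $s_j$ to be this inverse on the summands with $j(a)=j$, and $0$ on all other summands. The last assertion holds because $q^b\in A^{\an}$ for $b\in\Z^d$.
\end{proof}

\subsection{Comparison theorem}
In this subsection we are in case (0). Let $A_n$ be the completion of $\Lambda$ for the norm $f\mapsto\|\sigma^{-n}f\|$. Then $\sigma^n$ identifies $A$ with $A_n$; let $A_n^{\an}$ be the image of $A^{\an}$. The group $\Gamma_n$ acts on both rings. The identity of $\Lambda$ extends to maps $A_{n+1}\to A_n$, which correspond to $\sigma:A\to A$.

The elements $x_i=p^{-n}\log(q_i^{p^n})\in A_n$ are compatible as $n$ varies, and
$$A_n^{\an}=B\langle p^{n-2}x\rangle.$$
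For $v\in\Gamma_n$, the derivation $\partial_v$ has norm $\leq p^{-2}$ on $A_n^{\an}$, and $v$ acts there as $\exp(\partial_v)$.

A \emph{pro-quasi-isomorphism} is a map of towers of complexes that induces isomorphisms of pro-objects on cohomology. It induces a quasi-isomorphism on $\R\lim$.

\begin{lemma}\label{pro1}
The maps $C^\bullet(\Gamma_n,A_n^{\an})\to C^\bullet(\Gamma_n,A_n)$ form a pro-quasi-isomorphism.
\end{lemma}
\begin{proof}
Since $A^{\an}$ is a topological direct summand of $A$, it suffices to show that $\sigma^{k_0}$ is zero on $H^*(\Gamma,A/A^{\an})$. The group $\Gamma$ is commutative, so each $\gamma_j-1$ induces zero on cohomology. By Lemma \ref{tate}, $\pi$ therefore induces the identity. But $\sigma^{k_0}\pi$ is zero on $A/A^{\an}$.
\end{proof}

Let $z=(z_1,\dots,z_d)$ be the coordinates on $D^d$, and put $T_i=z_i-1$. We map $\Lambda$ to $\BB_I(D^d_{n,S})$ by $q^a\mapsto[z^a]$. This map is $\Gamma_n$-equivariant.

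\begin{lemma}\label{pro2}
The image of $\Lambda$ in $\BB_I(D^d_{n,S})$ is dense. For $m$ large and all $n$, the identity of $\Lambda$ extends to continuous maps
$$\BB_I(D^d_{n+m,S})\to A_n\to\BB_I(D^d_{n-m,S}).$$
\end{lemma}
\begin{proof}
In the $p$-adic completion $W(\Fp[z^{\pm1/p^\infty}])$ of $\Z[q^{\pm1/p^\infty}]$, we have
\begin{equation}\label{teich}
[T_i]^{1/p^k}=\lim_l\big(q_i^{1/p^{k+l}}-1\big)^{p^l},\qquad q_i^{1/p^k}=\lim_l\big(1+[T_i]^{1/p^{k+l}}\big)^{p^l}.
\end{equation}
By (B2),
$$\BB_I(D^d_{n,S})=B\big\langle([T]/[\varpi^{1/p^n}])^{1/p^\infty}\big\rangle.$$
So density follows from the first formula in \eqref{teich}. For the rest, we may assume by rescaling that $n=0$.

The ring $W(\Fp[z^{\pm1/p^\infty}])$ maps to the unit ball of $A$, and there $[T_i]\equiv q_i-1\equiv0$ modulo $p$. Hence $\|[T]^\nu\|\leq p^{d-|\nu|}$ in $A$, for all $\nu\in\Z[1/p]_{\geq0}^d$. If $p^m\geq\max I$, it follows that the monomials $([T]/[\varpi^{1/p^m}])^\nu$ are bounded in $A$. This defines a continuous homomorphism $\BB_I(D^d_{m,S})\to A$. It sends $[z^a]$ to $q^a$ by the second formula in \eqref{teich}.

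In $\BB_I(D^d_{-m,S})$, we have $\|[z_i^{1/p^m}]-1\|\leq c$, where $c=\max(p^{-\min I},p^{-1})<1$. Taking $p$-th powers $m$ times gives $\|[z_i]-1\|\leq c^{m+1}$, which is $\leq p^{-2}$ for large $m$. Since also $\|[z^a]\|\leq1$, we get the second map.
\end{proof}

\begin{lemma}\label{vanest}
There are quasi-isomorphisms
$$\mathcal{I}:A_n^{\an}\otimes{\textstyle\bigwedge^\bullet}V^*\to C^\bullet(\Gamma_n,A_n^{\an}),$$
compatible in $n$, where the source is the Koszul complex of the $\partial_v$.
\end{lemma}
\begin{proof}
For an alternating $k$-form $\omega$ on $V$ with values in $A_n^{\an}$, set
\begin{equation}\label{integral}
\mathcal{I}(\omega)(v_1,\dots,v_k)=\int_{1\geq t_1\geq\dots\geq t_k\geq0}\exp(t_1\partial_{v_1}+\dots+t_k\partial_{v_k})\,\omega(v_1,\dots,v_k)\,dt.
\end{equation}
Here we expand the exponential and integrate term by term. The integral of $t^\nu$ is the inverse of a product of $k$ positive integers $\leq|\nu|+k$, so the series converges. The formula integrates a differential form over the simplex with vertices $0,v_1,v_1+v_2,\dots$. Stokes' formula for polynomial forms is an identity over $\Q$, and it shows that $\mathcal{I}$ is a map of complexes.

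To see that it is a quasi-isomorphism, take $n=0$. The continuous cohomology of $\Gamma$ is computed by the Koszul complex of the $\gamma_j-1$ \cite[Lemma 7.3]{BMS}. The comparison map evaluates a cochain at $(\gamma_{j_1},\dots,\gamma_{j_k})$ and antisymmetrizes. The $k!$ permuted simplices fill the unit cube. So the composite of $\mathcal{I}$ with this map acts on the component of index $(j_1,\dots,j_k)$ as $U_{j_1}\cdots U_{j_k}$, where
$$U_j=\int_0^1\exp(t\partial_{\gamma_j})\,dt=\sum_{l\geq0}\frac{\partial_{\gamma_j}^l}{(l+1)!}.$$
Since $\|U_j-1\|<1$, the composite is an isomorphism.
\end{proof}

\begin{theorem}{\rm (Comparison theorem)}\label{comparison}
There are $\BB_I(S)$-linear quasi-isomorphisms
$$K_I(S)\xrightarrow{\sim}\R\Gamma(W_S,\BB_I).$$
They are compatible with $\varphi$ and natural in $I$, in $S$, and in the presentation $u$. In degree $0$, they send a series $f$ to the function $f(\log[z])$. Consequently, for every perfect complex $\sff$ on $X$,
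\begin{equation}\label{coefficients}
\R\Gamma(W_S,\R\tau_*\sff)\simeq\R\Gamma(X_S,\hSym\se^\vee\otimes\sff).
\end{equation}
\end{theorem}
\begin{proof}
Formula \eqref{integral}, followed by $x_i\mapsto\log[z_i]$, maps $K_I(S)$ to the \v{C}ech complex $C^\bullet(V,\BB_I(D^d_S))$ of the covering $D^d_S\to W_S$. This defines the morphism. It involves no choices, and the compatibilities can be read off from the formula.

By (B1) and (B2), the complex $C^\bullet(\Gamma_n,\BB_I(D^d_{n,S}))$ computes $\R\Gamma(W_{n,S},\BB_I)$. Also $\R\lim_nA_n^{\an}=B\{x\}$, because the transition maps between these Banach spaces have dense image. So, by \eqref{limit}, our morphism is the derived limit of the composites
\begin{align*}
A_n^{\an}\otimes{\textstyle\bigwedge^\bullet}V^*&\to C^\bullet(\Gamma_n,A_n^{\an})\to C^\bullet(\Gamma_n,A_n)\\
&\to C^\bullet(\Gamma_{n-m},\BB_I(D^d_{n-m,S})).
\end{align*}
The first two arrows are pro-quasi-isomorphisms by Lemmas \ref{vanest} and \ref{pro1}. The third is an isomorphism of pro-objects: by density, the maps of Lemma \ref{pro2} are equivariant, and their composites are the transition maps.

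Finally, \eqref{coefficients} follows from \eqref{tau} and \eqref{defsym}, since $\sff_I$ and $\sff_J$ are perfect.
\end{proof}

The case $\sff=\so$ proves Theorem \ref{main}(1). For the general case, use \eqref{special} to exhaust $\BC(\sm)$ by the affinoid perfectoid spaces $S_n=p^{-n}\Z_p^m\times D_n^{\deg\sm}$.

\begin{corollary}\label{general-rational}
For an arbitrary Banach-Colmez space $\BC(\sm)\times W$, we have
$$\R\Gamma(\BC(\sm)\times W,\Q_p)\simeq[\lim_nK_I(S_n)\xrightarrow{\varphi-1}\lim_nK_J(S_n)].$$
\end{corollary}
\begin{proof}
Apply the theorem to each $S_n$. The terms of $K_I(S_n)$ and $K_J(S_n)$ are Fr\'echet spaces, and the transition maps have dense image by (B2). So the higher limits vanish.
\end{proof}

\section{\'Etale cohomology and fundamental group}\label{sec-etale}
We turn to parts (2) and (3) of Theorem \ref{main}. Throughout this section we are in case ($p$) of Section \ref{sec-decomp}.

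\subsection{Acyclicity}
Write $\widetilde H^*(W_{n,S},-)$ for the cokernel of the pullback from $S$. The zero section makes it a functorial direct summand of the cohomology.

\begin{proposition}{\rm (Uniform acyclicity)}\label{uniform}
There is an integer $n_0$ such that, for all $S$ and $n$, the map
$$\widetilde H^*(W_{n,S},\Fp)\to\widetilde H^*(W_{n-n_0,S},\Fp)$$
is zero.
\end{proposition}
\begin{proof}
We have to show that pullback by a fixed power of $p$ kills $\widetilde H^*(W_{0,S},\Fp)$.

\vskip2mm
($\bullet$) \emph{Norms.} The families $(z^a)_{a\in\Sigma}$ and $(T^a)_{a\in\Sigma}$ are bases of the same $\Fp$-vector space. So $q\mapsto z$ identifies $A$ with
$$\so(D^d_{0,S})=R\langle(T/\varpi)^{1/p^\infty}\rangle,$$
and the spectral norm satisfies $|f|\leq\|f\|\leq p^d|f|$. For the spectral norm, the operators $\pi$ and $s_j$ of Lemma \ref{tate} have norm $\leq\kappa:=p^{d+1}$. The operator $\sigma$ is pullback by $p$, and it has norm $\leq1$.

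\vskip2mm
($\bullet$) \emph{Subquotients of $\so$.} For $b=p^k$, let $\so_{<b}=\varpi^{-k}\so^{\circ\circ}$. Its sections on an affinoid perfectoid space are the functions of spectral norm $<b$. It has no higher cohomology there, by (B1) and the formula $\so^{\circ\circ}=\bigcup_l\varpi^{1/p^l}\so^+$. For $c<b$ in $p^{\Z}$, put $Q(c,b)=\so_{<b}/\so_{<c}$. The \v{C}ech complex of $D^d_{0,S}\to W_{0,S}$ gives
$$H^*(W_{0,S},Q(c,b))=H^*(\Gamma,A_{<b}/A_{<c}).$$

Let $c'\geq\kappa c$ and $b'\geq\kappa b$, with $c'<b'$. We claim that the map
\begin{equation}\label{zero}
\sigma^k:\widetilde H^*(W_{0,S},Q(c,b))\to\widetilde H^*(W_{0,S},Q(c',b'))
\end{equation}
is zero for all $k$ beyond a bound that does not depend on $S$.

The operators $\pi$ and $s_j$ induce equivariant maps $A_{<b}/A_{<c}\to A_{<b'}/A_{<c'}$. By Lemma \ref{tate}, the natural map agrees with $\pi$ on cohomology. For $f\in A^{\an}=R\langle T/\varpi\rangle$, we have $\sigma f=f(T^p)$, and therefore
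$$|\sigma^lf-f(0)|\leq|\varpi|^{p^l-1}|f|.$$
So, as soon as $|\varpi|^{p^l-1}b'\leq c'$, the map $\sigma^{k_0+l}\pi$ takes values in the submodule $M=R_{<b'}/R_{<c'}$. This is a trivial $\Gamma$-module killed by $p$. On $H^i(\Gamma,M)=\Hom(\bigwedge^i\Gamma,M)$, the map $\sigma$ is multiplication by $p^i$, so it vanishes for $i>0$. The classes in $H^0(\Gamma,M)$ come from $S$. This proves the claim for $k>k_0+l$.

\vskip2mm
($\bullet$) \emph{Artin-Schreier theory.} Let $c\leq1<b$. The map $y\mapsto y^p-y$ is a surjection of sheaves $\so_{<b}\to\so_{<b^p}$ with kernel $\Fp$, and it is bijective on $\so_{<c}$. Thus
$$\Fp\simeq E(c,b):=[Q(c,b)\to Q(c,b^p)].$$
Consider the quasi-isomorphisms
$$E(\kappa^{-2},p)\to E(\kappa^{-1},\kappa p)\to E(1,\kappa^2p).$$
Choose $k$ so that \eqref{zero} vanishes for both terms of both maps. Then $\sigma^k$ sends a class in $\widetilde H^i(W_{0,S},\Fp)$ to a class that comes from $\widetilde H^{i-1}$ of the second term of $E(\kappa^{-1},\kappa p)$. A second application of $\sigma^k$ kills it. So we can take $n_0=2k$.
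\end{proof}

\begin{corollary}\label{general-finite}
We have $\R\Gamma(S,\Z/p^k)\simeq\R\Gamma(W_S,\Z/p^k)$ for all $S$ and $k$. Hence, for an arbitrary Banach-Colmez space,
$$\R\Gamma(\BC(\sm)\times W,\Z/p^k)\simeq\R\Gamma(\BC(\sm),\Z/p^k).$$
\end{corollary}
\begin{proof}
Combine the proposition with \eqref{limit} and induction on $k$. For the second claim, take the derived limit over the $S_n$.
\end{proof}

For $k=1$, the right-hand side is the Artin-Schreier complex of the ring $\so(\BC(\sm))$. For $\ell\neq p$, the ball $D_n^d$ is $\mathbf{F}_\ell$-acyclic and $\Gamma_n$ is a pro-$p$-group, so $W_n$ and $W$ are $\mathbf{F}_\ell$-acyclic. This completes the proof of Theorem \ref{main}(2).

\subsection{Simple connectedness}
Now take $S=\Spa F$, so that $A^{\an}=F\langle T/\varpi\rangle$. Let $\mathcal{H}$ be the completion of its fraction field for the Gauss norm, and let $L$ be a completed algebraic closure of $\mathcal{H}$. Let $\eta\in D_0^d(L)$ be the tautological point. For $k\geq1$, the \emph{generic ball} $\eta D^d_{-k,L}$ is defined by $|T-T(\eta)|\leq|\varpi|^{p^k}$.

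We will use that an affinoid algebra in characteristic $p$ and its completed perfection have the same finite \'etale covers \cite[Sec.\,3.1]{KL}. Let $G$ be a finite group.

\begin{lemma}\label{pgroup}
The restriction of a $G$-torsor on $D_0^d$ to $\eta D^d_{-1,L}$ has a reduction to a $p$-subgroup of $G$.
\end{lemma}
\begin{proof}
Let $O$ be the ring of functions on $\eta D^d_{-1,L}$. Let $\iota,\iota_0:A^{\an}\to O$ be the restriction map and the evaluation at $\eta$. We have $|\iota(f)-\iota_0(f)|\leq|\varpi||f|$ and $|\iota_0(f)|=|f|$. So $\iota(f)$ is a unit for $f\neq0$, and both maps extend to isometries $\mathcal{H}\to O$ that satisfy the same inequality.

In particular, the two maps $\so_{\mathcal{H}}\to O^\circ$ agree modulo $\varpi$. A finite \'etale $\so_{\mathcal{H}}$-algebra splits along $\iota_0$, which factors through $\so_L$. By Hensel's lemma it also splits along $\iota$. Hence $\iota$ extends to every finite unramified extension of $\mathcal{H}$.

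Over a suitable extension of this kind, the torsor reduces to the image of the inertia group of $\mathcal{H}$. The value group $|\mathcal{H}^\times|=|F^\times|$ is divisible, so this inertia group is pro-$p$.
\end{proof}

\begin{lemma}{\rm (Transfer)}\label{transfer}
If a $G$-torsor on $D_0^d$ is trivial on $\eta D^d_{-k,L}$, then it is trivial on $D^d_{-k}$.
\end{lemma}
\begin{proof}
Let $A'$ be the corresponding finite \'etale $A^{\an}$-algebra. The Taylor map $f(T)\mapsto f(T+Y)$ extends uniquely to a homomorphism
$$A'\to A'[[Y_1,\dots,Y_d]],\qquad f\mapsto\sum_\nu f_\nu Y^\nu,\qquad f_0=f.$$
Let $s:A'\to L$ be one of the finitely many points above $\eta$. By assumption, it extends to a section $A'\to L\langle Y/\varpi^{p^k}\rangle$, where $Y=T-T(\eta)$. By \'etaleness, this section is $f\mapsto\sum s(f_\nu)Y^\nu$. Therefore
$$\max_s|s(f_\nu)|\cdot|\varpi|^{p^k|\nu|}\to0.$$

Let $s_0:A'\to F$ be a point above $T=0$. For $g\in A'$, we have $|s_0(g)|\leq\max_s|s(g)|$, because the coefficients of the characteristic polynomial of $g$ lie in $A^{\an}$ and attain their maximum at $\eta$. So $f\mapsto\sum s_0(f_\nu)T^\nu$ takes values in $F\langle T/\varpi^{p^k}\rangle$. This is the required section.
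\end{proof}

\begin{theorem}\label{simply}
A Banach-Colmez space is connected and simply connected if and only if it is non-special.
\end{theorem}
\begin{proof}
Suppose first that $\sm\neq0$. By \eqref{special}, the space is either disconnected or has $D$ as a direct factor. The covering $y^p-y=T/\varpi$ of $D$ is nontrivial: its section through the origin is $-\sum_k(T/\varpi)^{p^k}$, which converges only for $|T|<|\varpi|$. So the space is neither simply connected nor $\Fp$-acyclic.

Now let $W$ be non-special. It is connected, being a quotient of $D^d$. Let $Z$ be a $G$-torsor on $W$, and let $Z'$ be its pullback to $W_{-1,L}$ along translation by $\eta$.

A connected component of $Z'$ is a torsor under a subgroup $G_0\subset G$. The connected components of its pullback to $D^d_{-1,L}$ form a set $G_0/G_1$, and $G_1$ is a $p$-group by Lemma \ref{pgroup}. The pro-$p$-group $\Gamma_{-1}$ acts transitively on this set. Hence $G_0$ is a $p$-group.

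If $G_0\neq1$, choose a surjection $G_0\to\Fp$. By Proposition \ref{uniform} for $S=\Spa L$, the associated $\Fp$-torsor is trivial on $W_{-1-n_0,L}$. So $Z'$ reduces there to the kernel. Iterating, we find that $Z'$ is trivial on $W_{-k,L}$, where $k=1+n_0v_p(|G|)$. By Lemma \ref{transfer}, $Z$ is trivial on $D^d_{-k}$.

The integer $k$ does not depend on $Z$. We can therefore apply this to the pullbacks of $Z$ by $p^{-n}:W\to W$, and we find that $Z$ is trivial on every $D_n^d$. The sections through a fixed point above the origin glue to a section on $D^d$. By \eqref{quotient}, $Z$ then comes from a homomorphism $V\to G$. This homomorphism is trivial since $V$ is divisible.
\end{proof}

\section{Morphisms of Banach-Colmez spaces}
It remains to draw the consequences of \eqref{coefficients} in degree $0$. For any Banach-Colmez space $W'=\BC(\se')$, it gives
\begin{equation}\label{maps}
\Mor(W_S,W')=H^0(W_S,\R\tau_*\se')=H^0(X_S,\hSym\se^\vee\otimes\se').
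\end{equation}
A morphism is called \emph{pointed} if it sends $0$ to $0$.

\subsection{Rigidity}
The next proposition contains Corollary \ref{rigid}.

\begin{proposition}\label{morphisms}
Let $W=\BC(\spp\oplus\stt\oplus\sn[1])$.
\begin{enumerate}
\item If $\sv$ is a vector bundle with slopes $\geq0$, then
$$\Mor(W_S,\BC(\sv))=\bigoplus_{k\geq0}H^0(X_S,\Sym^k\spp^\vee\otimes\sv),$$
and the sum is finite.
\item If $W=\BC(\sn[1])$, then every pointed morphism from $W$ to a Banach-Colmez space is additive. For a torsion sheaf $\stt'$, every morphism $W_S\to\BC(\stt')$ factors through $S$.
\item A morphism $\BC(\stt)\to\BC(\stt')$ induces a map of Banach spaces $H^0(X,\stt)\to H^0(X,\stt')$ that is differentiable at $0$. Its derivative comes from a morphism of coherent sheaves $\stt\to\stt'$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By \eqref{maps} and Lemma \ref{koszul}(1), a morphism is a $\varphi$-invariant entire series in $\spp_I^\vee$ with coefficients in $\sv_I\otimes\BB_I(S)$. Frobenius preserves weights, so the part of weight $k$ is a section of $\Sym^k\spp^\vee\otimes\sv$ on $X_S$. For large $k$ this bundle has negative slopes, so the section is zero.

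(2) By Lemma \ref{koszul}(3),
$$\Mor(W_S,\BC(\se'))=\bigoplus_iH^{-i}(X_S,{\textstyle\bigwedge^i}\sn^\vee\otimes\se').$$
The summand $i=0$ consists of the morphisms that factor through $S$. If $\se'=\stt'$, it is the only one. In general $\se'$ lives in degrees $\geq-1$, so the pointed morphisms over $F$ form the summand $\Hom(\sn[1],\se')$.

This identification is natural in the presentation $u$, and the right-hand side is an additive functor of $u$. Apply this to the sum and to the two projections $u\oplus u\to u$. We get $f(w+w')=f(w)+f(w')$.

(3) Choose $r$ so that $\stt_J=\stt'_J=0$. Then $H^0(X,\stt)=\stt_I=B_I^d/u(B_I^h)$, and likewise $H^0(X,\stt')=\stt'_I$. The $B_I$-linear maps between these modules are the morphisms $\stt\to\stt'$.

The ring $B_I\{x\}$ is flat over $B_I$, since it is torsion-free. So, by \eqref{maps}, a morphism is given by an entire series $g\in\stt'_I\otimes_{B_I}B_I\{x\}$ killed by all the $\partial_v$. By Taylor's formula, the function $g:B_I^d\to\stt'_I$ is invariant under translation by $u(B_I^h)$. The function it induces on $\stt_I$ is our morphism on $F$-points. The linear term $g_1$ of $g$ is $B_I$-linear and kills $u(B_I^h)$, and $g(x)-g(0)-g_1(x)=O(\|x\|^2)$.
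\end{proof}

\subsection{Classification}
\begin{proof}[Proof of Theorem \ref{classification}]
The conditions are sufficient by \eqref{special}, because $\Q_p^m$ is homeomorphic to $\Q_p$ for every $m\geq1$.

For the converse, we may assume after a translation that the isomorphism is pointed. Order the four types of summands as in \eqref{types}. Let $W_1$ be a space of one type, and let $W_2$ be a product of spaces of later types. We claim that every morphism $W_{2,S}\to W_1$ factors through $S$.
\begin{itemize}
\item If $W_1=\BC(\sm)$, this follows from Proposition \ref{morphisms}(1), since $\Sym^k\spp^\vee\otimes\sm$ has negative slopes for $k\geq1$.
\item If $W_1=\BC(\spp)$, it follows from the same statement, since $W_2$ has no summand of that type.
\item If $W_1=\BC(\stt)$, it is Proposition \ref{morphisms}(2).
\end{itemize}

Hence a pointed isomorphism $W_1\times W_2\to W_1'\times W_2'$ between two such products has the form
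$$(w_1,w_2)\mapsto(f_1(w_1),f_2(w_1,w_2)),$$
and so does its inverse. It follows that $f_1$ and $f_2(0,-)$ are pointed isomorphisms. Applying this three times, we get pointed isomorphisms between the factors of each type. We treat the four types in turn.

The diamond $\BC(\sm)$ has Krull dimension $\deg\sm$, and it is connected exactly when the slope $0$ does not occur. This gives condition (2).

A pointed isomorphism $\BC(\spp)\to\BC(\spp')$ and its inverse are polynomial. Their linear terms are mutually inverse, so $\spp\simeq\spp'$. In the same way, Proposition \ref{morphisms}(3) and the chain rule give $\stt\simeq\stt'$.

Finally, $H^1(\BC(\sn[1]),\BB_I)=\sn_I^\vee$ for all $I$, compatibly with $\varphi$ and with restriction. This follows from Theorem \ref{comparison} and Lemma \ref{koszul}(3). The left-hand side depends only on the diamond, so $\sn\simeq\sn'$.
\end{proof}

\subsection{Examples}
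Let $t\in H^0(X,\so(1))$ define the point $\infty$ with residue field $C$. Choose $r$ so that $t$ is invertible in $B_J$; then $B_I/t=C$.

\subsubsection{Affine spaces}
For $W=\mathbb{A}^d_C$, take $u=t\cdot\mathrm{Id}$. Then $K_I$ is the de Rham complex of $B_I\{x\}$ with its differential multiplied by $t$. By the Poincar\'e lemma, we have $K_J\simeq B_J$, $H^0(K_I)=B_I$, and $H^i(K_I)=\Omega^i(\mathbb{A}^d_C)^{\mathrm{d}=0}$ for $i\geq1$. We recover \eqref{affine}.

For $W=\BB^+_{\mathrm{dR}}/t^m$, the complex $K_I$ is quasi-isomorphic to the two-term complex given by $t^m\,d/dx$ on entire series in one variable. So
$$H^1(W,\Q_p)\simeq(\mathbf{B}^+_{\mathrm{dR}}/t^m)\{x\},\qquad H^i(W,\Q_p)=0\quad(i\geq2),$$
although $W$ has dimension $m$.

\subsubsection{Negative slopes}
The bundles $\bigwedge^i\sn^\vee$ have slopes $\geq0$, so Lemma \ref{koszul}(3) gives
$$H^i(\BC(\sn[1]),\Q_p)\simeq H^0(X,{\textstyle\bigwedge^i}\sn^\vee).$$
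These groups are themselves the points of Banach-Colmez spaces. For $\sn=\so(-1/h)$, the space is $\mathbb{A}^1_C/\Q_{p^h}$. It has dimension $1$, and its cohomology is nonzero in every degree from $0$ to $h$.

\subsubsection{Line bundles}\label{ex-line}
Let $W=\BC(\so(n))$ with $n\geq2$. Then $\R\Gamma(W,\BB_I)=B_I\{y\}$, where $\varphi(y)=p^ny$. Reduce modulo $t$: the untilted structure sheaf has no higher cohomology on $W$, and all its sections come from the quotient $W\to\mathbb{A}^1_C$ given by evaluation at $\infty$. Moreover, $H^i(W,\Q_p)=0$ for $i\geq2$, and $H^1(W,\Q_p)$ is the cokernel of $\varphi-1:B_I\{y\}\to B_J\{y\}$. Its summand of weight $k\geq1$ is
$$H^1(X,\so(-nk))\simeq(\mathbf{B}^+_{\mathrm{dR}}/t^{nk})/\Q_p.$$

Finally, let $E$ be a finite extension of $\Q_p$ and let $n\geq1$. The line bundle $\so(n)$ on the curve attached to $E$ pushes forward to a semistable bundle of slope $n/[E:\Q_p]$ on $X$. By Theorem \ref{simply}, its Banach-Colmez space over $F$ is simply connected if and only if $n>[E:\Q_p]$.

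\end{document}
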